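\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{examples*}{Examples}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathbf{G}}
\DeclareMathOperator{\Sch}{S}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\tr}{tr}

\title[An asymptotic Bott theorem in bounded degree]
{An asymptotic Bott theorem for complete intersections of bounded degree}
\author{Claude}
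\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study high Schur powers of the cotangent bundle of a general complete
intersection of small codimension $c$ in $\PP^N$. For the multiples of a
partition with $k$ parts, we show that the cohomology is concentrated in degree
$q=N-(k+1)c$, provided that $q$ exceeds a constant times $\sqrt{kN}$ and that
the equations have comparable degrees above a bound depending only on the
partition and on $N/q$. The theorem thus covers Fano manifolds. For symmetric
powers, it gives the vanishing conjectured by Debarre with a degree bound
independent of the dimension. The proof corrects the Fubini--Study metric of a
random complete intersection by a function of its second order jets.
\end{abstract}

\maketitle

\section*{Introduction}

Besides his ampleness conjecture, Debarre proposed in \cite{Deb} a statement
which makes sense in every codimension (Conjecture~23 of the arXiv version).
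If $X\subset\PP^N$ is the intersection of $c$ general hypersurfaces of high
degrees, and $a$ is an integer, one should have
\begin{equation}\label{eq:D}\tag{D}
H^i\bigl(X,\Sch^m\Omega_X\otimes\OO_X(a)\bigr)=0
\qquad\text{for } i\neq\max(N-2c,0)\text{ and } m\gg0 .
\end{equation}
For $c\geq N/2$ this says that $\Omega_X$ is ample, which is a theorem of Xie
\cite{Xie} and of Brotbek--Darondeau \cite{BD}. Etesse \cite{Ete} extended it to
the Schur power attached to a partition with $k$ parts, in the range
$(k+1)c\geq N$.

We are concerned with the opposite range. There, the vanishing for $i<N-2c$ is
due to Schneider \cite{Sch}, and the difficulty lies in the degrees $i>N-2c$.
For $c=1$, \eqref{eq:D} means that $T_X$ is not pseudoeffective, and this holds
from degree $3$ on \cite{HLS}. For $2\leq c<N/2$, one can deduce \eqref{eq:D}
from the general form of Xie's theorem by a slicing argument
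(Proposition~\ref{prop:slice}), with degrees at least $N^{N^2}$. The weaker,
positively twisted statement proved in \cite{Deb} already asks for degrees at
least $N+2$. In both cases $X$ is of general type. This leaves open whether the
degrees have to grow with $N$ at all, and what happens for other Schur powers.

\subsubsection*{Main results}
We work over $\C$. Our theorem says that high Schur powers of $\Omega_X$ have a
single nonzero cohomology group, as in Bott's theorem, and that this already
happens in bounded degree.

\begin{mainthm}
There is an absolute constant $C$ with the following property. Let
$\lambda=(\lambda_1\geq\dots\geq\lambda_k>0)$ be a partition, and put
$t=(|\lambda|+\lambda_1)/\lambda_k$. Let $N$, $c$, $d_1,\dots,d_c$ be positive
integers with
\[
q\coloneqq N-(k+1)c\ \geq\ C\sqrt{kN},
\qquad
d_1,\dots,d_c\ \geq\ (tN/q)^C .
\]
If $k\geq2$, assume also that $\max d_j\leq2\min d_j$. Let $X\subset\PP^N$ be a
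general complete intersection of multidegree $(d_1,\dots,d_c)$. Then, for every
integer $a$ and all $m\gg0$,
\[
H^i\bigl(X,\Sch^{m\lambda}\Omega_X\otimes\OO_X(a)\bigr)\neq0
\quad\Longleftrightarrow\quad i=q .
\]
\end{mainthm}

Here ``general'' refers to a nonempty Zariski open set.

\begin{examples*}\mbox{}
\begin{enumerate}
\item Let $\lambda=(1)$, $N\geq4C^2$ and $c\leq N/4$. All degrees
$d_j\geq4^C$ are allowed, whatever the values of $N$ and $c$.
\item Fix $\lambda$ and an integer $d\geq(2t)^C$. For $N$ large, the theorem
applies to the general intersection of $c\leq N/d$ hypersurfaces of degree $d$,
which is a Fano manifold.
\end{enumerate}
\end{examples*}

\begin{corollary*}
For every $\varepsilon>0$ there is an integer $d(\varepsilon)$ such that
\eqref{eq:D} holds for all $N$, all $c\leq(\frac12-\varepsilon)N$ and all
degrees $d_1,\dots,d_c\geq d(\varepsilon)$.
\end{corollary*}

The dependence on $\varepsilon$ cannot be removed (Remark~\ref{rem:sharp}).
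We have not computed $C$, and our method does not reach the narrow range
$0<q<C\sqrt{kN}$.

\subsubsection*{Key arguments of the proof}
As in \cite{Ete}, we replace Schur powers by line bundles on a flag bundle, on
which each hypersurface imposes $k+1$ scalar equations. Each of these equations
should produce one positive direction of curvature. By Totaro's openness theorem
\cite{Tot}, it suffices to achieve this for one complete intersection, and we
draw it at random.

Curvature of complete intersections has been studied by Mohsen \cite{Moh} and,
in the random setting, by Ancona--Gayet \cite{AnG}. They use the induced metric,
in fixed dimension and with degree tending to infinity. For our problem that
metric loses its positivity where the second fundamental form, contracted with
the flag, drops rank, and a dimension count does not rule this locus out. We add
to the weight of the metric a function of the small singular values of the
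contracted form. The missing positive directions are then supplied by the next
derivatives of the equations. Random matrix estimates show that few singular
values are small at any given point, so that the cost of the correction does not
grow with $N$. Finally, for $k=1$, Xie's ``product coup'' \cite{Xie} gives
arbitrary multidegrees.

\subsubsection*{Organization of the paper}\mbox{}

Section~\ref{se:prelim} reduces the theorem to a curvature statement;

Section~\ref{se:outline} formulates that statement and outlines its proof;

Section~\ref{se:proof} contains the proof;

Section~\ref{se:appl} gives the applications.

\section{Partial ampleness, Schur bundles and flag bundles}\label{se:prelim}

\subsection{Partial ampleness}
A line bundle $L$ on a projective scheme $Z$ is \emph{$q$-ample} if, for every
coherent sheaf $\mathcal F$, one has $H^i(Z,\mathcal F\otimes L^m)=0$ for $i>q$
and $m\gg0$. Resolving $\mathcal F$, one sees that it suffices to test the
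negative powers of one ample line bundle. If $Z$ is smooth, $L$ is
\emph{$q$-positive} if it has a smooth Hermitian metric whose curvature has at
most $q$ nonpositive eigenvalues at each point. This notion extends to
$\mathbb Q$-line bundles, which we write additively. We use three facts.
\begin{itemize}
\item[(F1)] A $q$-positive line bundle is $q$-ample \cite{AG}.
\item[(F2)] A line bundle is $q$-ample if it is so on each irreducible component
of $Z_{\mathrm{red}}$. Indeed, every coherent sheaf is a successive extension of
sheaves on these components.
\item[(F3)] In a flat projective family over an irreducible variety, a line
bundle which is $q$-ample on one fiber is $q$-ample on the very general fiber,
by semicontinuity. If the fibers are smooth and connected, $q$-ampleness is
Zariski open \cite[Theorems 6.3 and 8.1]{Tot}.
\end{itemize}

\subsection{Schur bundles and flag bundles}
Let $X\subset\PP^N$ be a smooth complete intersection of codimension $c\geq1$,
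and assume $q=N-(k+1)c>0$. A point of $\Grass(i,T_X)$ is a pair $(\ell,U)$, where
$\ell\subset\C^{N+1}$ is a line representing a point of $X$, and $U\supset\ell$
is a subspace of dimension $i+1$ of the affine tangent space. Let $H$ and $P_i$
be the line bundles with fibers $\ell^\vee$ and $\det U^\vee$. The tautological
subbundle of $T_X$ is $\operatorname{Hom}(\ell,U/\ell)$, so the determinant of
its dual is $P_i-(i+1)H$.

Put $\lambda_{k+1}=0$, and let $\Flag_\lambda(T_X)$ be the bundle of flags in
$T_X$ whose dimensions are the integers $i$ with $\lambda_i>\lambda_{i+1}$. It
carries the line bundle
\[
L_\lambda=\sum_{i=1}^k(\lambda_i-\lambda_{i+1})P_i-(|\lambda|+\lambda_1)H .
\]
By Bott's theorem \cite[Ch.~4]{Wey}, $mL_\lambda+aH$ has the same cohomology as
$\Sch^{m\lambda}\Omega_X\otimes\OO_X(a)$.

\begin{lemma}\label{lem:flag}
If $P_k-tH$ is $q$-positive on $\Grass(k,T_X)$, where
$t=(|\lambda|+\lambda_1)/\lambda_k$, then $L_\lambda$ is $q$-positive.
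\end{lemma}

\begin{proof}
We have $L_\lambda=\lambda_k(P_k-tH)+\sum_{i<k}(\lambda_i-\lambda_{i+1})P_i$. The
last sum has a semipositive metric, positive along the fibers of
$\Flag_\lambda(T_X)\to\Grass(k,T_X)$. Hence the total curvature is positive on
the preimage of any tangent subspace on which that of $P_k-tH$ is positive.
\end{proof}

\subsection{Cohomology in degrees at most $q$}
The next lemma is classical in spirit (compare \cite{BR,Sch}).

\begin{lemma}\label{lem:low}
Let $\mu$ be a partition with at most $k$ parts, and let $a<|\mu|-kc-N$. Then
$H^i(X,\Sch^\mu\Omega_X\otimes\OO_X(a))=0$ for $i<q$.
\end{lemma}

\begin{proof}
The Schur complex of the conormal inclusion
$\mathcal N^\vee\to\Omega_{\PP^N}|_X$ is a left resolution of $\Sch^\mu\Omega_X$
\cite[\S2.4]{Wey}. Its $j$th term is the sum of the bundles
$\Sch^{\nu^*}\mathcal N^\vee\otimes\Sch^{\mu/\nu}\Omega_{\PP^N}|_X$ with
$\nu\subset\mu$ and $|\nu|=j$. Only partitions $\nu$ with at most $k$ rows and
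$c$ columns contribute, so the length is at most $kc$. Each term is a sum of
restrictions of bundles $\Sch^\rho\Omega_{\PP^N}\otimes\OO(-b)$, with $b\geq0$
and $|\rho|\geq|\mu|-kc$. For any such $b$ and $\rho$ we have $a-b-|\rho|<-N$, so
by Bott's theorem $\Sch^\rho\Omega_{\PP^N}\otimes\OO(a-b)$ has cohomology only in
degree $N$. By the Koszul complex, its restriction to $X$ has no cohomology in
degrees less than $N-c$. The lemma follows, as $q=N-c-kc$.
\end{proof}

\begin{proposition}\label{prop:reduction}
If $L_\lambda$ is $q$-ample, then $X$ satisfies the conclusion of the Main
Theorem.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:low}, only the nonvanishing in degree $q$ remains. Let
$f_1,\dots,f_c$ be the equations of $X$, and let $y_1,\dots,y_k\in\C^{N+1}$ be
general. The $kc$ equations $Df_j(x)[y_i]=0$ define a subset of $X$ which
contains a projective variety $R$ of dimension $q$. The linear space spanned by
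the $y_i$ is transverse to $X$, hence disjoint from $R$. So the spaces
$U_i=\langle x,y_1,\dots,y_i\rangle$ embed $R$ in $\Flag_\lambda(T_X)$. On $R$ we
have $P_i=H$, and thus $L_\lambda=-|\lambda|H$. Therefore
$H^q(R,mL_\lambda+aH)\neq0$ for $m\gg0$. Applying $q$-ampleness to the twisted
ideal sheaf of $R$, we see that this group is a quotient of
$H^q(\Flag_\lambda(T_X),mL_\lambda+aH)$ for $m\gg0$.
\end{proof}

\section{Outline of the proof}\label{se:outline}

\subsection{Setting and notation}
Put $\GG=\Grass(k,T_{\PP^N})$ and $P=P_k$. A \emph{frame} at $(\ell,U)\in\GG$ is
an orthonormal basis $(x,v_1,\dots,v_k)$ of $U$ with $x\in\ell$.

For the product coup we need to differentiate only some of the equations. Let
$F=(f_1,\dots,f_h)$ be a tuple of homogeneous polynomials of prescribed degrees
$d_j\in[d,2d]$, fix $0\leq h'\leq h$, and put
\[
Z_F=\bigl\{(\ell,U)\in\GG:\ f_j(x)=0\ (j\leq h),\quad
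Df_j(x)|_U=0\ (j\leq h')\bigr\},
\]
\[
r=h+kh',\qquad q=N-r .
\]
This is the zero locus of a section of a vector bundle of rank $r$, and the
sections obtained in this way generate the bundle. So $Z_F$ is smooth of
codimension $r$ for general $F$. If $h=h'=c$ and $F$ defines a smooth complete
intersection $X$, then $Z_F=\Grass(k,T_X)$.

We choose $F$ at random, by setting
$f_j=\sum_{|I|=d_j}\gamma_{j,I}\sqrt{d_j!/I!}\,z^I$, where the $\gamma_{j,I}$ are
independent centered complex Gaussian variables of variance $1/N$. This law is
invariant under the unitary group.

\begin{theorem}\label{thm:metric}
There is an absolute constant $C_1$ such that, if
\[
t\in\mathbb Q,\quad t\geq k+1,\qquad q\geq C_1\sqrt{kN},\qquad d\geq(tN/q)^{C_1},
\]
then $P-tH$ is $q$-positive on $Z_F$ with probability at least $1/2$.
\end{theorem}

Put $B=(tN/q)\log d$. We write $a\lesssim b$ if $a\leq B^{C'}b$ for an absolute
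constant $C'$ which does not depend on $C_1$. Thus $k$, $t$, $N/q$ and absolute
constants are all $\lesssim1$. We have $d\geq2^{C_1}$ and
$B\leq d^{1/C_1}\log d$, and the symbol is used finitely many times. Choosing
$C_1$ last, we may therefore assume that
\begin{equation}\label{eq:absorb}
a\lesssim b\quad\text{implies}\quad a\leq d^{1/200}\,b .
\end{equation}
Note also that $q\geq C_1k$.

\subsection{The Fubini--Study metric}
Fix a frame. For $u=(\xi,\eta_1,\dots,\eta_k)\in(U^\perp)^{k+1}$, let
$\gamma_u(z)$ be the holomorphic curve in $\GG$ defined by the vectors $x+z\xi$
and $v_i+z\eta_i$. We identify $u$ with $\gamma_u'(0)$, and call it
\emph{horizontal}. Horizontal vectors form a subspace of codimension $k$ in the
tangent space of $\GG$. For a function $\psi$, write
$\mathcal L\psi(u)=\partial_z\partial_{\bar z}(\psi\circ\gamma_u)(0)$ for its
Levi form. The standard metric on $P-tH$ has local weight
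$\varphi=\log|x\wedge v_1\wedge\dots\wedge v_k|^2-t\log|x|^2$, and
\begin{equation}\label{eq:FS}
\mathcal L\varphi(u)=|\eta|^2-(t-1)|\xi|^2,
\qquad\text{where }|\eta|^2=\textstyle\sum_i|\eta_i|^2 .
\end{equation}

Define a linear map $A\colon U^\perp\to\C^r$ and a bilinear map
$T\colon U^\perp\times U^\perp\to\C^r$ by
\begin{align*}
Aw&=\Bigl(\bigl(d^{-1/2}Df_j(x)[w]\bigr)_{j\leq h},\
\bigl(d^{-1}D^2f_j(x)[v_i,w]\bigr)_{j\leq h',\,i\leq k}\Bigr),\\
T(w,w')&=\Bigl(\bigl(d^{-1}D^2f_j(x)[w,w']\bigr)_{j\leq h},\
\bigl(d^{-3/2}D^3f_j(x)[v_i,w,w']\bigr)_{j\leq h',\,i\leq k}\Bigr).
\end{align*}
For $p\in\C^r$ put $T_p=\langle T,p\rangle$. Since $\dim U^\perp=r+(q-k)$, the
map $A$ has $r$ singular values. They depend only on the point of $\GG$, because
a change of frame composes $A$ with a unitary map.

\subsection{Correcting the metric}
If $u$ is tangent to $Z_F$, then $|A\xi|$ is roughly at most $|\eta|/\sqrt d$.
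So \eqref{eq:FS} is positive unless $\xi$ almost lies in the kernel of $A$. This
proves the theorem at the points where $A$ has no small singular value. However,
the locus where $A$ drops rank has expected codimension $q-k+1$, which is less
than $\dim Z_F$.

We therefore add to $\varphi$ a multiple of a function $\varPsi$ which behaves
like the sum of the squares of the small singular values. The derivative of $A$
in the direction $u$ is close to $\sqrt d\,T(\xi,\cdot)$. If $p$ is almost
orthogonal to the image of $A$, the Levi form of $\varPsi$ is then large unless
$T_p(\xi,\cdot)$ is small on the kernel of $A$. It remains to show that $T_p$
has large rank on this kernel, uniformly in the point and in $p$.

\section{Proof of the main theorem}\label{se:proof}

In Sections~\ref{ss:random} to~\ref{ss:count} we assume the hypotheses of
Theorem~\ref{thm:metric}, and we set
\[
\tau=d^{-1/12},\qquad\alpha=d^{-1/3},\qquad s=\lceil620\,kN/q\rceil .
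\]
Then $s\lesssim1$, and $s\leq q/8$ for $C_1$ large.

\subsection{Uniform estimates for random equations}\label{ss:random}
For a unit vector $x$, consider the norm $\|w\|_x=|w|+\sqrt d\,|\langle w,x\rangle|$
on $\C^{N+1}$. Let $\|F\|_\infty$ be the maximum of the Euclidean norm of $F$ on
the unit sphere.

\begin{lemma}\label{lem:cauchy}
For any tuple $F$ of homogeneous polynomials of degrees at most $2d$, for
$|x|=1$ and $\nu\leq4$, one has
\[
|D^\nu F(x)[w_1,\dots,w_\nu]|\leq C_0\|F\|_\infty\,d^{\nu/2}\prod_i\|w_i\|_x
\]
with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
If $\|w\|_x\leq d^{-1/2}$, then $|x+w|^2\leq1+3/d$, and so
$|F(x+w)|\leq e^3\|F\|_\infty$. Apply the Cauchy inequalities on this ball.
\end{proof}

In particular $F$ is $2C_0d\|F\|_\infty$-Lipschitz on the unit ball, and the
operator norms satisfy $\|A\|,\|T\|\lesssim\|F\|_\infty$. The next estimate is of
a standard type (compare \cite{Sza}).

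\begin{lemma}\label{lem:matrix}
Let $G$ be an $a\times b$ matrix, $a\leq b\leq N$, with independent centered
complex Gaussian entries. Assume that their variance is constant along each row
and at least $1/(2N)$. Let $1\leq l\leq a$ and $\kappa=b-a+l$. The probability
that $G$ has at least $l$ singular values $\leq\sigma$ is at most
$(6N\sigma/\kappa)^{2\kappa l}$.
\end{lemma}

\begin{proof}
Shrinking rows does not increase singular values, so we may assume that all
variances equal $1/(2N)$. Put $\nu=b-a$. The eigenvalues $y_1<\dots<y_a$ of
$2N\,GG^*$ have density \cite[Ch.~3]{For}
\[
\frac1{J(a,\nu)}\prod_iy_i^\nu e^{-y_i}\prod_{i<j}(y_j-y_i)^2,
\qquad J(a,\nu)=\prod_{j=0}^{a-1}j!\,(j+\nu)!\,.
\]
We integrate over $y_l\leq y\coloneqq2N\sigma^2$. For $i\leq l<j$ use
$(y_j-y_i)^2\leq y_j^2$, and for $i\leq l$ use
$e^{-y_i}\leq e^{\kappa-\kappa y_i/y}$. The integral is then at most
\[
\Bigl(\frac{ey}\kappa\Bigr)^{\kappa l}\,\frac{J(l,\nu)\,J(a-l,\nu+2l)}{J(a,\nu)}
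=\Bigl(\frac{ey}\kappa\Bigr)^{\kappa l}\,
\prod_{i=0}^{l-1}\frac{(b+i)!}{(a-l+i)!}\cdot\frac{i!}{(\kappa+i)!}.
\]
Each factor of the last product is at most
$(2N)^\kappa/\kappa!\leq(2eN/\kappa)^\kappa$. This gives the bound
$(2eN\sigma/\kappa)^{2\kappa l}$.
\end{proof}

\begin{proposition}\label{prop:random}
With probability at least $1/2$, the following three properties hold.
\begin{enumerate}
\item[(i)] $\|F\|_\infty\lesssim1$.
\item[(ii)] At every frame, at most $s$ singular values of $A$ are smaller than
$\tau$.
\item[(iii)] At every frame and for every unit vector $p\in\C^r$, there is a
subspace $K\subset U^\perp$ such that $\|A|_K\|\lesssim d^{-1}$, and such that the
bilinear form $T_p|_{K\times K}$ has at least $s+1$ singular values $\geq\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a unit vector $x$, the variable $N|F(x)|^2$ is a sum of $h\leq N$ independent
standard exponential variables. So $|F(x)|^2\geq R$ has probability at most
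$2^Ne^{-NR/2}$. By the Lipschitz bound, $\|F\|_\infty$ is at most twice the
maximum of $|F|$ on a $(4C_0d)^{-1}$-net of the sphere, which we can take with at
most $(12C_0d)^{2N+2}$ points. Taking for $R$ a large constant times $\log d$, we
get (i) with probability at least $3/4$.

Now fix a frame and a unit vector $p$, and complete the frame by an orthonormal
basis $(w_a)$ of $U^\perp$. In these coordinates, the components of the vectors
$Aw_a$ and $T(w_a,w_b)$, $a<b$, are multiples of distinct coefficients of $F$.
They are therefore independent, and their variances are among
\[
\frac{d_j}{dN},\qquad\frac{d_j(d_j-1)}{d^2N},\qquad
\frac{d_j(d_j-1)(d_j-2)}{d^3N}.
\]
These are at least $1/(2N)$ and do not depend on $a,b$. Moreover $T$ is
independent of $A$: the former involves monomials of degree two in the
coordinates of $U^\perp$, and the latter monomials of degree one.

We apply Lemma~\ref{lem:matrix} twice, with $\sigma=2\tau$ and $\kappa\geq q/8$.
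Then $6N\sigma/\kappa\lesssim\tau$, so the bound of the lemma is at most
$d^{-\kappa l/10}$, by \eqref{eq:absorb}.

First take $G=A$ and $l=s$; if $s>r$ there is nothing to prove. Here
$\kappa=q-k+s\geq q/2$. So $A$ has fewer than $s$ singular values $\leq2\tau$,
except with probability at most $d^{-qs/20}\leq d^{-31kN}$.

Next condition on $A$, and choose in $\ker A$ two orthogonal subspaces $K_1,K_2$
of dimension $b=\lfloor(q-k)/2\rfloor\geq q/4$. By independence and unitary
invariance, the matrix of $T_p$ on $K_1\times K_2$ satisfies the hypotheses of
the lemma. Take $l=\kappa=b-s\geq q/8$. Except with probability at most
$d^{-q^2/640}\leq d^{-31kN}$, this matrix has at least $s+1$ singular values
$>2\tau$. The same then holds for $T_p$ on $\ker A\times\ker A$.

The pairs formed by a frame and a unit vector $p$ lie in a ball of radius
$\sqrt{k+2}$, in a real vector space of dimension at most $10kN$. So they have a
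$d^{-2}$-net with at most $d^{30kN}$ elements. With probability at least $1/2$,
property (i) holds and the two conclusions above hold at every point of the net.

An arbitrary frame is the image of a frame of the net by a unitary map $g$ with
$\|g-1\|\lesssim d^{-2}$. Transported by $g$, the tensors $A,T$ of $F$ at the
first frame are those of $F\circ g$ at the second. Since
$\|F\circ g-F\|_\infty\lesssim d^{-1}$, they differ from those of $F$ at the
second frame by $\lesssim d^{-1}$ in operator norm. Moving $p$ by $d^{-2}$ changes
$T_p$ by $\lesssim d^{-2}$. So all singular values move by less than $\tau$. This
gives (ii), and also (iii), with $K$ the image by $g$ of the kernel at the point
of the net.
\end{proof}

We now fix $F$ satisfying (i)--(iii), with $Z_F$ smooth of codimension $r$.

\subsection{Derivatives of $A$}
Let $\Pi$ be the orthogonal projection onto $U^\perp$. We extend $A$ to
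$\C^{N+1}$ as $A\circ\Pi$, with the same notation. Given a frame and a horizontal
vector $u=(\xi,\eta)$, we equip $\gamma_u(y)$, for $y$ real, with the frame
obtained from $(x+y\xi,v_i+y\eta_i)$ by the Gram--Schmidt process. Dots denote
derivatives at $y=0$. Put $\rho^2=d|\xi|^2+|\eta|^2$.

\begin{lemma}\label{lem:derivatives}
One has $\|\dot A\|\lesssim\rho$ and $\|\ddot A\|\lesssim\rho^2$. At a point of
$Z_F$, one has
\begin{equation}\label{eq:Adot}
|\dot Aw-\sqrt d\,T(\xi,w)|\lesssim|\eta|\,|w|\qquad(w\in U^\perp).
\end{equation}
If moreover $u$ is tangent to $Z_F$, then
\begin{equation}\label{eq:tangent}
|A\xi|\lesssim d^{-1/2}|\eta| .
\end{equation}
\end{lemma}

\begin{proof}
The Gram matrix of $(x+y\xi,v_i+y\eta_i)$ differs from the identity by at most
$y^2|u|^2$. Hence $\dot x=\xi$, $\dot v_i=\eta_i$ and $\ddot x=-|\xi|^2x$, and the
first and second derivatives of the frame and of $\Pi$ are $\lesssim|u|$ and
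$\lesssim|u|^2$ respectively.

Let $w(y)$ be either $v_i(y)$, or $\Pi(y)w_0$ with $|w_0|\leq1$. Differentiating
$\langle w(y),x(y)\rangle=0$ gives $|\langle\dot w,x\rangle|\lesssim|\xi|$ and
$|\langle\ddot w,x\rangle|\lesssim|\xi||u|$. Thus
\[
\|w\|_x\leq1,\qquad
\|\dot w\|_x+\sqrt d\,\|\dot x\|_x\lesssim\rho,\qquad
\|\ddot w\|_x+\sqrt d\,\|\ddot x\|_x\lesssim\rho^2 .
\]
The first two bounds now follow from the product rule and Lemma~\ref{lem:cauchy}.

For $w\in U^\perp$ we have
$\dot\Pi w=-\langle w,\xi\rangle x-\sum_i\langle w,\eta_i\rangle v_i$. The
components of $\dot Aw-\sqrt d\,T(\xi,w)$ are
\[
d^{-1/2}Df_j[\dot\Pi w]\quad(j\leq h),\qquad
d^{-1}\bigl(D^2f_j[\eta_i,w]+D^2f_j[v_i,\dot\Pi w]\bigr)\quad(j\leq h').
\]
On $Z_F$, Euler's relation gives $Df_j[x]=0$ for $j\leq h$, and
$D^2f_j[v_i,x]=0$ for $j\leq h'$. So the terms containing $\xi$ vanish, and
Lemma~\ref{lem:cauchy} bounds the others. This is \eqref{eq:Adot}.

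If $u$ is tangent to $Z_F$, then $Df_j[\xi]=0$ for $j\leq h$, and
$D^2f_j[v_i,\xi]=-Df_j[\eta_i]$ for $j\leq h'$. This gives \eqref{eq:tangent}.
\end{proof}

\subsection{The correction term}
Since $\alpha\leq\tau/8$, there is a smooth even function $\chi$ on $\mathbb R$
such that
\[
\chi'(y)=y\ \text{ for }|y|\leq\alpha,\qquad
\chi'(y)=0\ \text{ for }|y|\geq\tau,\qquad
|\chi'|\leq2\alpha,\qquad\chi''\geq-4\alpha/\tau .
\]
Define
\[
\varPsi=\tr\chi(M),\qquad M=\begin{pmatrix}0&A\\A^*&0\end{pmatrix}.
\]
The eigenvalues of the Hermitian matrix $M$ are the singular values of $A$, their
opposites, and zeros. So $\varPsi$ is a well-defined smooth function on $\GG$.

At a given frame, let $W\subset U^\perp$ and $W'\subset\C^r$ be the sums of the
eigenspaces of $A^*A|_{U^\perp}$ and of $AA^*$ for the eigenvalues
$\leq\alpha^2$. By (ii),
\begin{equation}\label{eq:dim}
\dim W=q-k+\dim W',\qquad\dim W'\leq s .
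\end{equation}

\begin{lemma}\label{lem:levi}
For every horizontal $u$, and all $w\in W$ and $p\in W'$ of norm at most $1$,
\[
\mathcal L\varPsi(u)\geq\tfrac14|\langle\dot Aw,p\rangle|^2-d^{-1/5}\rho^2 .
\]
\end{lemma}

\begin{proof}
In an orthonormal eigenbasis of $M$, with eigenvalues $\mu_a$, the
Daleckii--Krein formula \cite[\S V.3]{Bha} gives
\[
\ddot\varPsi=\tr\bigl(\chi'(M)\ddot M\bigr)
+\sum_{a,b}\frac{\chi'(\mu_a)-\chi'(\mu_b)}{\mu_a-\mu_b}\,|\dot M_{ab}|^2 ,
\]
where the quotient means $\chi''(\mu_a)$ if $\mu_a=\mu_b$. Call $a$ \emph{active}
if $0<|\mu_a|<\tau$. By (ii) there are at most $2s$ active indices, and
$\chi'(\mu_a)=0$ for the others. So the first term is at least
$-4s\alpha\|\ddot A\|$.

The quotient is always at least $-4\alpha/\tau$, and it is nonnegative unless $a$
or $b$ is active. The sum of the $|\dot M_{ab}|^2$ over one row or one column is
at most $\|\dot A\|^2$. So the negative terms of the double sum contribute at
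least $-16s(\alpha/\tau)\|\dot A\|^2$. If $|\mu_a|,|\mu_b|\leq\alpha$, the
quotient equals $1$. These terms add up to at least
$|\langle\dot Aw,p\rangle|^2$, because the spectral subspace of $M$ for
$[-\alpha,\alpha]$ contains $W'\oplus W$.

Now $\alpha/\tau=d^{-1/4}$, so Lemma~\ref{lem:derivatives} and
\eqref{eq:absorb} give
$\ddot\varPsi\geq|\langle\dot Aw,p\rangle|^2-d^{-1/5}\rho^2$. Finally,
$4\mathcal L\varPsi(u)$ is the sum of the values of $\ddot\varPsi$ for $u$ and
for $\sqrt{-1}\,u$.
\end{proof}

\subsection{Counting the positive directions}\label{ss:count}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
We equip $P-tH$ with the metric of weight $\varphi+d^{-4/5}\varPsi$. Suppose that,
at some point, its curvature is nonpositive on a subspace of dimension $q+1$ of
the tangent space of $Z_F$. The horizontal vectors of this subspace form a space
$E$ of dimension at least $q-k+1$. For $u=(\xi,\eta)\in E$, and for $w\in W$ and
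$p\in W'$ of norm at most $1$, formula \eqref{eq:FS} and Lemma~\ref{lem:levi} give
\[
(1-d^{-1})|\eta|^2+\tfrac14d^{-4/5}|\langle\dot Aw,p\rangle|^2\leq t|\xi|^2 .
\]
In particular $|\eta|\lesssim|\xi|$. So $u\mapsto\xi$ maps $E$ isomorphically onto
a subspace $V\subset U^\perp$. By \eqref{eq:tangent} and \eqref{eq:Adot}, for all
$\xi\in V$, $w\in W$ and $p\in W'$,
\begin{equation}\label{eq:small}
|A\xi|\lesssim d^{-1/2}|\xi|,\qquad
|T_p(\xi,w)|\lesssim d^{-1/10}|\xi|\,|w|\,|p| .
\end{equation}

Let $Q$ be the orthogonal projection of $U^\perp$ onto $W$. By the definition of
$W$, one has $|w-Qw|\leq|Aw|/\alpha$ for every $w\in U^\perp$. Hence
\begin{equation}\label{eq:close}
|w-Qw|\lesssim d^{-1/6}|w|
\end{equation}
for $w\in V$. So $Q$ is injective on $V$, and $\dim QV\geq q-k+1$. By
\eqref{eq:dim}, the space $W'$ is nonzero, and $QV$ has codimension at most $s$
in $W$.

Choose a unit vector $p\in W'$, and let $K$ be given by (iii). Then
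\eqref{eq:close} also holds on $K$. The subspace $K'=\{w\in K:Qw\in QV\}$ has
codimension at most $s$ in $K$. Let $w\in K'$, and write $Qw=Q\xi$ with
$\xi\in V$. Then $|\xi|\leq2|w|$ and $|w-\xi|\lesssim d^{-1/6}|w|$. For every
$w'\in K$, the bounds \eqref{eq:small}, \eqref{eq:close} and $\|T\|\lesssim1$
yield
\[
|T_p(w,w')|\leq|T_p(\xi,Qw')|+\|T\|\bigl(|w-\xi|\,|w'|+|\xi|\,|w'-Qw'|\bigr)
\lesssim d^{-1/10}|w|\,|w'| .
\]
By \eqref{eq:absorb}, the norm of $T_p$ on $K'\times K$ is smaller than
$\tau=d^{-1/12}$. So $T_p|_{K\times K}$ has at most $s$ singular values
$\geq\tau$. This contradicts (iii).
\end{proof}

\subsection{From one complete intersection to the general one}

\begin{proof}[Proof of the Main Theorem]
We take $C=2C_1+2$, and note that $t\geq k+1$. By
Proposition~\ref{prop:reduction}, we must show that $L_\lambda$ is $q$-ample for
general $X$.

Assume first that $\max d_j\leq2\min d_j$. Apply Theorem~\ref{thm:metric} with
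$h=h'=c$ and $d=\min d_j$. With Lemma~\ref{lem:flag}, it gives a smooth complete
intersection for which $L_\lambda$ is $q$-positive. We conclude by (F1) and (F3).

Now let $k=1$, with no condition on the ratios of the degrees. Then $t=2$, and
$L_\lambda$ is a positive multiple of $P-2H$. Put $d=\lceil(2N/q)^{C_1}\rceil$.
Each $d_j$ is at least $d^2$, so it is a sum of integers equal to $d$ or $d+1$.
Following \cite{Xie}, let $f_j$ be a product of very general polynomials of these
degrees. Let $Z_0\subset\GG$ be the scheme defined by $Df_j(x)|_U=0$ for
$1\leq j\leq c$.

The $j$th condition holds exactly when one factor of $f_j$ satisfies the same
condition, or two distinct factors vanish at $x$. For each $j$, select either one
factor or two. Let $F$ be the tuple of the selected factors, with the $h'$ single
ones listed first. Then $h=h'+2(c-h')$, and so $r=2c$. As a set, $Z_0$ is the
union of the finitely many $Z_F$ obtained in this way.

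The factors are very general. So, by Theorem~\ref{thm:metric}, (F1) and (F3),
each $Z_F$ is smooth of codimension $2c$, and $P-2H$ is $q$-ample on it. By (F2),
$P-2H$ is $q$-ample on $Z_0$. Moreover $Z_0$ has the expected codimension, so the
family of these zero schemes is flat over a neighborhood of $(f_1,\dots,f_c)$ in
the space of all tuples of degrees $d_1,\dots,d_c$. By (F3), $P-2H$ is $q$-ample
on $\Grass(1,T_X)$ for very general $X$, and hence for general $X$.
\end{proof}

\section{Applications}\label{se:appl}

\subsection{Debarre's vanishing in bounded degree}
For small $N$ we use Xie's theorem \cite[Theorem 1.3 of the arXiv version]{Xie}.
It states that if $2c+q\geq N$, if $X\subset\PP^N$ is the intersection of $c$
general hypersurfaces, and if $Y\subset X$ is cut out by $q$ further general
hypersurfaces, all of degrees at least $N^{N^2}$, then $\Omega_X|_Y$ is ample.

\begin{proposition}\label{prop:slice}
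Statement \eqref{eq:D} holds for $c<N/2$ and degrees at least $N^{N^2}$.
\end{proposition}

\begin{proof}
We use the slicing argument of \cite{Kur}. Let $q=N-2c$, and let
$Y=Y_0\subset\dots\subset Y_q=X$ be the successive intersections. Fix $a$. We
claim that, for $m$ large,
\[
H^i\bigl(Y_l,\Sch^m\Omega_X\otimes\OO_{Y_l}(b)\bigr)=0
\qquad\text{for all } i>l\text{ and all } b\geq a .
\]
For $l=0$, ampleness makes $\Sch^m\Omega_X|_Y$ an $a$-regular sheaf, which gives
the claim. Suppose that it holds for $Y_{l-1}$, which is cut out in $Y_l$ by an
equation of degree $\delta$. For $i>l$, the group on $Y_l$ with twist $b$ then
injects into the one with twist $b+\delta$. Iterating, we see that it vanishes by
Serre's theorem. The case $l=q$ and Lemma~\ref{lem:low} give \eqref{eq:D}.
\end{proof}

\begin{proof}[Proof of the Corollary]
If $c\leq(\frac12-\varepsilon)N$, then $q\geq2\varepsilon N$. For
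$N\geq(C/2\varepsilon)^2$, the Main Theorem applies to all degrees at least
$\varepsilon^{-C}$. Proposition~\ref{prop:slice} covers the finitely many
remaining values of $N$.
\end{proof}

\begin{remark}\label{rem:sharp}
Fix $q\geq1$ and $d\geq2$. For $c$ large, no smooth intersection of $c$
hypersurfaces of degree $d$ in $\PP^N$, $N=2c+q$, satisfies \eqref{eq:D} for all
$a$.

Indeed, assume that $X$ does, and let $0<u\leq1$ be rational. By
\cite[Lemma 3.2]{Tot} and Lemma~\ref{lem:low}, the bundle
$\Sch^m\Omega_X\otimes\OO_X((1-u)m)$ has cohomology only in degree $q$, for $m$
large and divisible. The coefficient of $m^{2\dim X-1}$ in its Euler
characteristic is a positive multiple of the Segre number
\[
\sigma(u)=[z^{c+q}]\ \frac{(1+(u-1)z)\,(1+(d-1+u)z)^c}{(1+uz)^{N+1}},
\]
so $(-1)^q\sigma(u)\geq0$. Take $u=(d-1)y/(cN)$, with $y>0$ rational. Expanding,
and using dominated convergence as $c\to\infty$, we find
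\[
\frac{(-1)^q\sigma(u)}{(d-1+u)^c\,(Nu)^{q-1}}\ \longrightarrow\
\sum_{j\geq0}\frac{(-y)^j}{j!\,(q-1+j)!}=y^{(1-q)/2}J_{q-1}(2\sqrt y).
\]
The Bessel function $J_{q-1}$ takes negative values, which gives a contradiction.
\end{remark}

\subsection{Differential operators}
By Serre duality, the Main Theorem also describes the symmetric powers of the
tangent bundle. The following statement applies in particular to the Fano
manifolds of the introduction.

\begin{corollary}
Let $X$ be as in the Main Theorem, with $\lambda=(1)$. For $m\gg0$, the group
$H^i(X,\Sch^mT_X)$ is nonzero exactly when $i=c$. The cohomology
$H^i(X,\mathcal D_X)$ of the sheaf of differential operators is
infinite-dimensional for $i=c$, and finite-dimensional otherwise.
\end{corollary}

\begin{proof}
The canonical bundle of $X$ is a power of $\OO_X(1)$, and $\dim X-q=c$. This
gives the first assertion. The order filtration $(\mathcal D_m)$ has graded
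pieces $\Sch^mT_X$. So, for $i\neq c$, the maps
$H^i(\mathcal D_{m-1})\to H^i(\mathcal D_m)$ are eventually surjective, and
therefore eventually bijective. For $m\gg0$, we are left with exact sequences
\[
0\to H^c(\mathcal D_{m-1})\to H^c(\mathcal D_m)\to H^c(\Sch^mT_X)\to0 .
\]
Passing to the direct limit proves the second assertion.
\end{proof}

\end{document}
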